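\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ui}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\df}{\operatorname{def}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sr}{\operatorname{sr}}
\newcommand{\adj}{\operatorname{adj}}

\begin{document}

\title[Ulam stability of elementary linear groups]{On Ulam stability of the elementary linear group over a commutative ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove that $EL_n(A)$ is Ulam stable for every finitely generated commutative ring $A$ and every $n\geq 6$. That is, every uniformly approximate finite-dimensional unitary representation is uniformly close to a true one, with constants independent of the dimension. This applies to the universal lattices $SL_n(\mathbb{Z}[x_1,\ldots,x_k])$, whose bounded generation by elementary matrices is an open problem. The same holds for all $n\geq 3$ over any euclidean ring, including $\mathbb{C}[x]$, where bounded generation is known to fail. The absence of unbounded quasi-homomorphisms is the one-dimensional case.
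\end{abstract}

\section{\textbf{Introduction and main results}}\label{sec:intro}
All groups in this paper are discrete, and all rings are commutative with unit. We put $A_k=\mathbb{Z}[x_1,\ldots,x_k]$. A smaller matrix group is placed in the upper left corner of a larger one. The symbol $\|\cdot\|$ denotes the operator norm, and $\ui{\cdot}$ denotes an arbitrary unitarily invariant norm on $M_d(\mathbb{C})$.

Let $f$ be a map from a group $\Gamma$ to the unitary group of a Hilbert space, with $f(1)=1$. Its \textit{defect} is
$$
\df(f)=\sup_{g,h\in\Gamma}\|f(gh)-f(g)f(h)\|,
$$
and $f$ is an \textit{$\varepsilon$-representation} if $\df(f)\leq\varepsilon$. In finite dimension we define $\df_{\ui{\cdot}}(f)$ in the same way.

\begin{defn}
A group $\Gamma$ is \textit{Ulam stable} if for each $\delta>0$ there is $\varepsilon>0$ such that, for every $d$ and every $\varepsilon$-representation $f\colon\Gamma\to U(d)$, some homomorphism $\pi\colon\Gamma\to U(d)$ satisfies $\sup_g\|f(g)-\pi(g)\|\leq\delta$.
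\end{defn}

The basic positive result is due to D. Kazhdan.

\begin{thm}[\cite{Kaz}; see also \cite{BOT}]\label{thm:kaz}
If $\varepsilon<1/200$, then every $\varepsilon$-representation of an amenable group is uniformly within $2\varepsilon$ of a unitary representation on the same space.
\end{thm}

Ulam stability is a non-commutative strengthening of the vanishing of quasi-homomorphisms. Indeed, let $\phi$ be a homogeneous quasi-homomorphism on a perfect group. The defect of $e^{it\phi}$ tends to $0$ with $t$, whereas $e^{it\phi}$ stays far from the trivial character unless $\phi=0$. M. Mimura \cite{Mim} proved that $SL_n(R)$ has no unbounded quasi-homomorphisms if $R$ is euclidean and $n\geq6$. He also raised the corresponding problem for the \textit{universal lattices} $SL_n(A_k)$.

Much less is known when $d$ is arbitrary. M. Burger, N. Ozawa and A. Thom \cite{BOT} proved that $SL_n$, $n\geq3$, over a ring of $S$-integers is Ulam stable. Their proof rests on bounded generation \cite{CK,Mor}. L. Glebsky, A. Lubotzky, N. Monod and B. Rangarajan \cite{GLMR} treated many higher rank lattices by passing to the ambient semisimple group. Lamplighter groups and Thompson groups are treated in \cite{FR}. For universal lattices with $k\geq1$ there is no ambient semisimple group, and bounded generation by elementary matrices is an open question \cite{Shal}. For $SL_n(\mathbb{C}[x])$ it is false \cite{Kal}.

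Our goal is to prove Ulam stability for these groups nevertheless. We first fix some notation. The group $EL_n(A)$ is generated by the elementary matrices $e_{ij}(a)$, and it is perfect for $n\geq3$. For an ideal $I$, let $T_n(I)$ be the set of $EL_n(A)$-conjugates of the $e_{ij}(a)$ with $a\in I$. Let $EL_n(A,I)$ be the group generated by $T_n(I)$, and let $GL_n(A,I)$ be the kernel of reduction modulo $I$. By a theorem of A. Suslin \cite{Sus}, $EL_n(A_k)=SL_n(A_k)$ for $n\geq3$.

\begin{thm}[Main Theorem]\label{thm:main}
For $n\geq6$ and $k\geq0$ there is $\varepsilon_0=\varepsilon_0(n,k)>0$ with the following property. Let $A$ be a ring generated by $k$ elements, let $\Gamma=EL_n(A)$, and let $f\colon\Gamma\to U(d)$ be an $\varepsilon_0$-representation of any dimension $d$. Then there is a homomorphism $\pi\colon\Gamma\to U(d)$ with finite image such that
$$
\sup_{g\in\Gamma}\ui{f(g)-\pi(g)}\leq 24\,\df_{\ui{\cdot}}(f)
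$$
for every unitarily invariant norm. In particular, $\Gamma$ is Ulam stable.
\end{thm}

The unnormalized Schatten norms dominate the operator norm, so $\Gamma$ is uniformly stable with respect to each of them as well.

For rings of small stable rank, neither finite generation nor the bound $n\geq 6$ is needed. We normalize the stable rank so that $\sr(A)\leq1$ for finite rings and $\sr(A)\leq 2$ for euclidean rings.

\begin{thm}\label{thm:sr}
Let $n\geq3$ and let $A$ be any ring with $\sr(A)\leq n-1$. Then the conclusions of Theorem~\ref{thm:main} hold for $EL_n(A)$, with $\varepsilon_0$ depending only on $n$. In particular, they hold for $SL_n(R)$ whenever $R$ is euclidean and $n\geq3$.
\end{thm}

Both theorems come from the next one, which is our substitute for bounded generation. It allows infinite-dimensional Hilbert spaces.

\begin{thm}\label{thm:gap}
For each $r\geq3$ there is $\eta=\eta(r)>0$ with the following property. Let $I$ be an ideal of a ring $A$, and assume either
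\begin{itemize}
\item[$(1)$] $n\geq 2r$, or
\item[$(2)$] $n=r\geq\sr(A)+1$.
\end{itemize}
Let $f$ be an $\varepsilon$-representation of $EL_n(A)$ with $\varepsilon\leq\eta$. Suppose that $\|f(e_{ij}(a))-1\|\leq\eta$ for all $i\neq j$ and all $a\in I$. Then $\|f(g)-1\|\leq2\varepsilon$ for all $g\in EL_r(A,I)$.
\end{thm}

An element $g$ may be a very long product of elementary matrices, so the triangle inequality gives no useful bound. We attach to $g$ a sequence $\gamma_m(g)$, which behaves like the sequence of its powers up to errors of bounded length. When $g$ is multiplied by an elementary matrix, every $\gamma_m(g)$ changes by a word whose length is independent of $g$ and $m$. Unitary groups have no small subgroups, and this removes the error after each step.

The case $A=F[x]$, with $F$ an infinite field, deserves mention. This ring has no proper ideals of finite index. The proof then shows that for $n\geq3$ and small $\varepsilon$, every finite-dimensional $\varepsilon$-representation of $SL_n(F[x])$ is within $2\varepsilon$ of the trivial representation. For $F=\mathbb{C}$ this happens although the commutator length is unbounded \cite{DV}.

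We close the introduction by listing the ideas taken from earlier work. The passage to a finite quotient in Section~\ref{sec:pre} follows \cite{BOT}. The use of a small corner inside a larger elementary group follows \cite{Mim}. Powers of $2\times2$ matrices play a related role in \cite{CK}, and the compactness arguments are in the style of Carter, Keller and Paige \cite{Mor}. Lemma~\ref{lem:conj} is a relation of the kind underlying G. Almkvist's computation of the Grothendieck group of endomorphisms \cite{Alm}. What matters here is that its size is fixed.

\section{\textbf{Preliminaries on $\varepsilon$-representations}}\label{sec:pre}
For an $\varepsilon$-representation $f$, we write $\nu(g)=\|f(g)-1\|$.

\begin{lem}\label{lem:basic}
The following hold:
\begin{itemize}
\item[$(1)$] $\nu(gh)\leq\nu(g)+\nu(h)+\varepsilon$ and $\nu(hgh^{-1})\leq\nu(g)+3\varepsilon$.
\item[$(2)$] If $\nu(g)\leq1/2$, then $\frac32\nu(g)\leq\nu(g^2)+\varepsilon$.
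\item[$(3)$] If $\nu\leq1/2$ on a subgroup $H$, then $\nu\leq2\varepsilon$ on $H$. In finite dimension, moreover, $\ui{f(g)-1}\leq2\df_{\ui{\cdot}}(f)$ for $g\in H$.
\end{itemize}
\end{lem}

\begin{proof}
Item $(1)$ is the triangle inequality. If $\nu(g)\leq1/2$, then $\|(f(g)+1)^{-1}\|\leq2/3$, and
$$
f(g)-1=(f(g)^2-1)(f(g)+1)^{-1}.
$$
This gives $(2)$, as well as its analogue for $\ui{\cdot}$. Taking suprema over $H$, which are finite, gives $(3)$.
\end{proof}

Finite dimension enters in an essential way through the next lemma.

\begin{lem}\label{lem:ideal}
Let $n\geq3$ and $\varepsilon<1/200$, and let $f\colon EL_n(A)\to U(d)$ be an $\varepsilon$-representation. Then $A$ has an ideal $I$ of finite index such that $\nu\leq5\varepsilon$ on $T_n(I)$.
\end{lem}

\begin{proof}
The upper unitriangular subgroup of $EL_3(A)$ is nilpotent. By Theorem~\ref{thm:kaz}, the restriction of $f$ to it is within $2\varepsilon$ of a representation $\rho$. Decompose $\mathbb{C}^d=\bigoplus V_\xi$ into the non-zero isotypic spaces of the central subgroup $e_{13}(A)\cong A$. Put
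$$
I_\xi=\{a\in A:\xi(ab)=1\text{ for all }b\in A\}.
$$
This is an ideal on which $\xi$ is trivial.

The abelian group $e_{23}(A)$ has finitely many eigencharacters on $V_\xi$. The operator $\rho(e_{12}(a))$ permutes them, multiplying each by $b\mapsto\xi(ab)^{\pm1}$. Hence $A/I_\xi$ acts freely on a non-empty finite set, and so it is finite.

Let $I=\bigcap I_\xi$. Then $\rho$ is trivial on $e_{13}(I)$, so $\nu\leq2\varepsilon$ there. Every element of $T_n(I)$ is conjugate in $EL_n(A)$ to an element of $e_{13}(I)$, and Lemma~\ref{lem:basic}$(1)$ applies.
\end{proof}

\begin{lem}\label{lem:index}
If $n\geq3$ and $I$ has finite index in $A$, then $EL_n(A,I)$ has finite index in $EL_n(A)$.
\end{lem}

\begin{proof}
The standard commutator formula \cite{Vas2} states that
$$
[EL_n(A),GL_n(A,I)]=EL_n(A,I).
$$
Thus the center of $EL_n(A)/EL_n(A,I)$ has finite index. By Schur's theorem this group has finite commutator subgroup. Being perfect, it is finite.
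\end{proof}

The following proposition reduces our theorems to an estimate on a subgroup of finite index.

\begin{prop}\label{prop:finite}
Let $f\colon\Gamma\to U(d)$ be an $\varepsilon$-representation with $\varepsilon\leq1/1000$. Suppose that $\nu\leq1/2$ on a normal subgroup $N$ of finite index. Then there is a representation $\pi$ of $\Gamma/N$ such that $\ui{f(g)-\pi(g)}\leq24\df_{\ui{\cdot}}(f)$ for all $g$ and all unitarily invariant norms.
\end{prop}

\begin{proof}
Write $\varepsilon'=\df_{\ui{\cdot}}(f)$. Define $\bar f$ on $Q=\Gamma/N$ by evaluating $f$ at coset representatives, the trivial coset being represented by $1$. By Lemma~\ref{lem:basic}$(3)$,
$$
\ui{f(g)-\bar f(gN)}\leq3\varepsilon',\qquad \df_{\ui{\cdot}}(\bar f)\leq4\varepsilon',\qquad \df(\bar f)\leq4\varepsilon .
$$
Theorem~\ref{thm:kaz} gives a representation $\pi_0$ of $Q$ within $1/100$ of $\bar f$ in operator norm. Put
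$$
u=\frac1{|Q|}\sum_{x\in Q}\bar f(x)\pi_0(x)^{-1},\qquad
p=\frac1{|Q|}\sum_{x\in Q}\pi_0(x)^*u^*u\,\pi_0(x).
$$
Then $\|u\|\leq1$ and $\|u-1\|\leq1/100$, and $p$ commutes with $\pi_0$. For $y\in Q$,
$$
\bar f(y)u-u\pi_0(y)=\frac1{|Q|}\sum_{x\in Q}\bigl(\bar f(y)\bar f(x)-\bar f(yx)\bigr)\pi_0(x)^{-1},
$$
so $\ui{\bar f(y)u-u\pi_0(y)}\leq4\varepsilon'$. Comparing $(u\pi_0(y))^*u\pi_0(y)$ with $(\bar f(y)u)^*\bar f(y)u=u^*u$, we get $\ui{p-u^*u}\leq8\varepsilon'$.

Both $p$ and $u^*u$ are within $1/50$ of $1$ in operator norm. The binomial series therefore gives $\ui{p^{-1/2}-(u^*u)^{-1/2}}\leq8\varepsilon'$. So the unitary $w=u(u^*u)^{-1/2}$ and the matrix $w_0=up^{-1/2}$ satisfy
$$
\ui{w-w_0}\leq8\varepsilon',\qquad \ui{\bar f(y)w_0-w_0\pi_0(y)}\leq5\varepsilon'.
$$
Hence $\ui{\bar f(y)-w\pi_0(y)w^*}\leq21\varepsilon'$. The representation $\pi=w\pi_0w^*$ does not depend on the choice of norm, and it has the required property.
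\end{proof}

\section{\textbf{Proof of Theorem~\ref{thm:gap}}}\label{sec:gap}
Let $g$ be an $r\times r$ matrix over a ring $D$, and let $\chi_g(z)=\det(z-g)$. We identify $D^r$ with the polynomials in $z$ of degree less than $r$. The \textit{companion matrix} $C_g$ is multiplication by $z$ modulo $\chi_g$. In particular, $C_1$ is the companion matrix of $(z-1)^r$. For $g\in EL_r(A,I)$ and $m\geq1$ we define
$$
\gamma_m(g)=g^m\,C_g^{-m}\,C_1^{m}.
$$
The matrix $C_g^{-1}C_1$ fixes the first $r-1$ basis vectors, has determinant $1$, and is congruent to $1$ modulo $I$. Therefore
\begin{equation}\label{eq:comp}
C_g^{-1}C_1=e_{1r}(a_1)\cdots e_{r-1,r}(a_{r-1})\quad\text{with all }a_i\in I.
\end{equation}
As $C_1\in SL_r(\mathbb{Z})$, it follows that $\gamma_m(g)\in EL_r(A)\cap GL_r(A,I)$. Note also that $\gamma_m(1)=1$. Theorem~\ref{thm:gap} will follow from this claim:

\bigskip
\textbf{Claim.} \textit{There is $c=c(r)\geq1$ with the following property. Assume $(1)$ or $(2)$ of Theorem~\ref{thm:gap}. For all $g\in EL_r(A,I)$, $s\in T_r(I)$ and $m\geq1$, each of}
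$$
\gamma_1(g)g^{-1},\qquad \gamma_{2m}(g)\gamma_m(g)^{-2},\qquad \gamma_m(sg)\gamma_m(g)^{-1}
$$
\textit{is a product of at most $c$ elements of $T_n(I)$.}
\bigskip

We begin without the ideal, over an arbitrary ring $D$. We call an element of $GL_{2r}(D)$ \textit{short} if it is a product of a number of elementary matrices that is bounded in terms of $r$ alone. The bound may grow from line to line, but it never depends on $D$, on the matrices involved, or on $m$. We use three facts.
\begin{itemize}
\item Upper and lower unitriangular matrices are short.
\item For $p,q\in GL_r(D)$, the matrices $\diag(p,p^{-1})$ and $\diag([p,q],1)$ are short. This is Whitehead's lemma.
\item A $GL_{2r}(D)$-conjugate of a short matrix is short. Indeed, $EL_N$ is normal in $GL_N$ over every ring when $N\geq3$ \cite{Sus}. Applying this to the generic invertible matrix and a generic elementary matrix gives a bound valid over all rings.
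\end{itemize}
We write $x\sim y$ when $xy^{-1}$ is short.

\begin{lem}\label{lem:conj}
Let $g\in M_r(D)$, let $v$ be a column and $w$ a row of length $r$, and put $g'=g+vw$. Let $e$ be the column corresponding to the polynomial $1$. Then
$$
M=\begin{pmatrix}g&0\\-ew&C_{g'}\end{pmatrix}\quad\text{and}\quad
M'=\begin{pmatrix}g'&0\\-ew&C_{g}\end{pmatrix}
$$
satisfy $MP=PM'$ for some upper unitriangular $P\in GL_{2r}(D)$.
\end{lem}

\begin{proof}
We write vectors of $D^{2r}$ as pairs consisting of a column and a polynomial of degree less than $r$. Induction on $j$ gives
$$
M^j(v,0)=\Bigl(g^jv,\ -\sum_{i<j}(wg^{j-1-i}v)\,z^i\Bigr)\qquad(0\leq j\leq r).
$$
By the Cayley--Hamilton theorem, $(\chi_g(z)-\chi_g(g))/(z-g)=\adj(z-g)$. Hence
$$
\chi_g(M)(v,0)=\bigl(0,\ -w\adj(z-g)v\bigr).
$$
On the other hand, $\chi_g(M)(0,1)=(0,\chi_g-\chi_{g'})$. Since $\chi_{g'}=\chi_g-w\adj(z-g)v$, the vector $y=(v,1)$ satisfies $\chi_g(M)y=0$.

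Define $P$ by $P(x,0)=(x,0)$ and $P(0,z^j)=M^jy$ for $0\leq j<r$. The second component of $M^jy$ is monic of degree $j$, so $P$ is upper unitriangular. The identity $\chi_g(M)y=0$ shows that $MP=PM'$ on the vectors $(0,z^j)$. On the remaining vectors,
$$
MP(x,0)=(gx,-wx)=(g'x,0)-(wx)\,y=PM'(x,0).\qedhere
$$
\end{proof}

\begin{lem}\label{lem:power}
If $g$ and $g'=g+vw$ are both invertible, then for all $m\geq1$,
$$
\diag(g'^{\,m}C_{g'}^{-m},1)\sim\diag(g^mC_g^{-m},1).
$$
\end{lem}

\begin{proof}
By Lemma~\ref{lem:conj}, $M'^{\,m}=P^{-1}M^mP$. As $P$ is short, $M'^{\,m}\sim M^m$. Both powers are block lower triangular, so
$$
\diag(g'^{\,m},C_g^m)\sim\diag(g^m,C_{g'}^m).
$$
Multiply on the right by $\diag(C_{g'}^{-m},C_g^{-m})$, and put $q=C_{g'}^mC_g^{-m}$. We obtain
$$
\diag(g'^{\,m}C_{g'}^{-m},1)\sim\diag(g^mC_g^{-m},1)\,\diag(q^{-1},q).
$$
The last factor is short.
\end{proof}

To take the ideal into account we use the double ring
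$$
D=\{(a,b)\in A\times A:a-b\in I\}.
$$
A matrix over $D$ is a pair of matrices over $A$ that are congruent modulo $I$.

\begin{lem}\label{lem:double}
If $(x,1)\in GL_N(D)$ is a product of $\ell$ elementary matrices over $D$, then $x$ is a product of $\ell$ elements of $T_N(I)$.
\end{lem}

\begin{proof}
Write the $j$-th factor as $(t_jy_j,y_j)$, where $y_j$ is elementary and $t_j\in T_N(I)$. Then $y_1\cdots y_\ell=1$. Moving all $y_j$ to the right in $x=t_1y_1\cdots t_\ell y_\ell$ replaces each $t_j$ by a conjugate.
\end{proof}

For case $(2)$ we also need to descend from size $2r$ to size $r$.

\begin{lem}\label{lem:descend}
For $r\geq3$ and $\ell\geq1$ there is $\ell'$ with the following property. Let $\sr(A)\leq r-1$ and $x\in GL_r(A,I)$. If $\diag(x,1)$ is a product of at most $\ell$ elements of $T_{2r}(I)$, then $x$ is a product of at most $\ell'$ elements of $T_r(I)$.
\end{lem}

\begin{proof}
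Suppose that $(A_{(i)},I_i,x_i)$ is a counterexample for $\ell'=i$, and let $(R,J,x)$ be a non-principal ultraproduct of these triples. The stable rank condition is first order, so $\sr(R)\leq r-1$. The matrix $\diag(x,1)$ is a finite product of $GL_{2r}(R)$-conjugates of elementary matrices with off-diagonal entry in $J$. It lies in $EL_{2r}(R,J)$, because this subgroup is normal in $GL_{2r}(R)$ \cite{Sus}.

The injective stability theorem \cite{Vas1} states that
$$
GL_r(R,J)\cap EL_N(R,J)=EL_r(R,J)\qquad\text{for }N\geq r\geq\sr(R)+1.
$$
So $x$ is a finite product of elements of $T_r(J)$, each conjugator being a finite product of elementary matrices. By \L o\'s's theorem, almost every $x_i$ has an expression of the same length. This is a contradiction.
\end{proof}

\begin{proof}[Proof of the Claim]
The assertion on $\gamma_1(g)g^{-1}$ follows from \eqref{eq:comp}.

For the second element, consider the following elements of $GL_r(D)$, where $D$ is the double ring:
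$$
X=(g^m,1),\qquad Y=(C_g^{-m},C_1^{-m}),\qquad Z=(C_1^m,C_1^m).
$$
Then $XYZ=(\gamma_m(g),1)$ and $X^2Y^2Z^2=(\gamma_{2m}(g),1)$. The element $X^2Y^2Z^2(XYZ)^{-2}$ is a product of three commutators in $GL_r(D)$. Thus $(\gamma_{2m}(g)\gamma_m(g)^{-2},1)$ is short in $GL_{2r}(D)$.

For the third element, write $s=1+avw$, with $a\in I$, $v$ a column and $w$ a row over $A$. The matrices $(g,g)$ and $(sg,g)$ in $GL_r(D)$ differ by the product of the column $(av,0)$ and the row $(wg,wg)$. By Lemma~\ref{lem:power}, the pair
$$
\bigl((sg)^mC_{sg}^{-m}(g^mC_g^{-m})^{-1},\ 1\bigr)=\bigl(\gamma_m(sg)\gamma_m(g)^{-1},\ 1\bigr)
$$
is short in $GL_{2r}(D)$.

By Lemma~\ref{lem:double}, the second and third elements are products of a bounded number of elements of $T_{2r}(I)$. This settles case $(1)$, and Lemma~\ref{lem:descend} then settles case $(2)$.
\end{proof}

We can now finish the proof of Theorem~\ref{thm:gap}. Take $\eta=1/(50c)$ and put $\beta=5c\eta=1/10$. By Lemma~\ref{lem:basic}$(1)$, $\nu\leq4\eta$ on the symmetric set $T_n(I)$. Hence $|\nu(x)-\nu(y)|\leq\beta$ whenever $xy^{-1}$ is a product of at most $c$ elements of $T_n(I)$. For $g\in EL_r(A,I)$ set
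$$
\mu(g)=\sup_{m\geq1}\nu(\gamma_m(g)).
$$

Suppose that $\mu(g)\leq1/2$. Lemma~\ref{lem:basic}$(2)$ and the Claim give, for all $m$,
$$
\tfrac32\,\nu(\gamma_m(g))\leq\nu(\gamma_m(g)^2)+\varepsilon\leq\nu(\gamma_{2m}(g))+\beta+\varepsilon\leq\mu(g)+2\beta .
$$
Taking the supremum yields $\mu(g)\leq4\beta$. For any $s\in T_r(I)$, the Claim now gives
$$
\mu(sg)\leq\mu(g)+\beta\leq5\beta=1/2 .
$$

Since $\mu(1)=0$, induction on word length shows that $\mu\leq4\beta$ on all of $EL_r(A,I)$. By the Claim once more, $\nu(g)\leq\nu(\gamma_1(g))+\beta\leq1/2$ on this group. Lemma~\ref{lem:basic}$(3)$ improves the bound to $2\varepsilon$.
\hfill$\square$

\section{\textbf{Proof of Theorem~\ref{thm:main} and Theorem~\ref{thm:sr}}}\label{sec:main}
We start with the shorter of the two proofs.

\begin{proof}[Proof of Theorem~\ref{thm:sr}]
Let $\varepsilon_0=\min\{\eta(n)/5,\,1/1000\}$, and let $I$ be given by Lemma~\ref{lem:ideal}. Case $(2)$ of Theorem~\ref{thm:gap} shows that $\nu\leq2\varepsilon_0$ on $EL_n(A,I)$. This normal subgroup has finite index by Lemma~\ref{lem:index}, so Proposition~\ref{prop:finite} applies. For a euclidean ring $R$ we have $\sr(R)\leq2$ and $EL_n(R)=SL_n(R)$.
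\end{proof}

For the Main Theorem we have to pass from the $3\times3$ corner to the whole group. The tool is L. Vaserstein's bounded reduction. As it appeared only in a preprint, we include a proof, which follows Suslin's method.

\begin{thm}[\cite{Vas3}]\label{thm:vas}
For $n\geq3$ and $k\geq0$ there is $\ell$ such that every $g\in SL_n(A_k)$ can be written as $g=bh$, where $b$ is a product of at most $\ell$ elementary matrices and $h\in SL_2(A_k)$.
\end{thm}

\begin{proof}
A \textit{move} is right multiplication by an elementary matrix or by an element of $SL_2(A_k)$. We show that any unimodular row $v=(v_1,\ldots,v_n)$ is carried to $(0,\ldots,0,1)$ by a number of moves bounded in terms of $n$ and $k$. This suffices. Indeed, clearing the last column and inducting on $n$ expresses $g$ by a bounded number of such factors. Conjugates of elementary matrices have bounded elementary length, as noted in Section~\ref{sec:gap}, so the factors from $SL_2(A_k)$ can be collected on the right.

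For $k=0$, one replaces pairs of entries by their greatest common divisor and zero. Let $k\geq1$. By prime avoidance, adding multiples of $v_1$ to the other entries makes the ideal $(v_2,\ldots,v_n)$ have height at least $2>\dim\mathbb{Z}$. By Suslin's monic polynomial theorem \cite[Chapter III]{Lam}, after an automorphism of $A_k$ this ideal contains a polynomial that is monic in $t=x_k$. With $n-1$ further moves we may thus assume that $v_1$ is monic of positive degree in $t$ over $B=A_{k-1}$.

Let $\mathfrak m_1,\ldots,\mathfrak m_j$ be distinct maximal ideals of $B$. The ring $\prod_i(B/\mathfrak m_i)[t]/(v_1)$ is artinian. Hence some $w\in v_2+(v_3,\ldots,v_n)$ is a unit in it. The resultant $\rho=\operatorname{Res}_t(v_1,w)\in B$ avoids every $\mathfrak m_i$, and $\rho=pv_1+qw$ for some $p,q\in B[t]$. We choose such resultants one after another, each avoiding a maximal ideal above every minimal prime of the ideal generated by the previous ones. Since $\dim B=k$, at most $k+1$ of them generate the unit ideal.

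Let $\rho$ be one of these resultants, and let $y,y'\in A_k$ be congruent modulo $\rho$. We pass from $v(y)$ to $v(y')$, where $y$ and $y'$ are substituted for $t$, as follows.
\begin{itemize}
\item Replace the second entry by $w(y)$.
\item Replace $v_i(y)$ by $v_i(y')$ for $i\geq3$. This is possible because $\rho\in(v_1(y),w(y))$.
\item Apply $H(y)^{-1}H(y')$, where $H=\left(\begin{smallmatrix}v_1&w\\-q&p\end{smallmatrix}\right)$. This matrix lies in $SL_2(A_k)$, because $\det H=\rho$ and $H(y)\equiv H(y')$ modulo $\rho$. It changes the first two entries to $v_1(y')$ and $w(y')$.
\item Replace the second entry by $v_2(y')$.
\end{itemize}
The number of moves used depends only on $n$. Since $t$ is a sum of multiples of the chosen resultants, at most $k+1$ such passages lead from $v(t)$ to $v(0)$. This is a row over $A_{k-1}$, and induction on $k$ ends the proof.
\end{proof}

We need a relative version, with a bound independent of the ideal. Let $St_n$ and $St$ be the Steinberg groups, with generators $x_{ij}(a)$, and let $K_2(n,R)$ be the kernel of $St_n(R)\to EL_n(R)$. We use the following known facts.
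\begin{itemize}
\item[(a)] The kernel of $St_n(R)\to St_n(R/J)$ is normally generated by the $x_{ij}(a)$ with $a\in J$.
\item[(b)] If $\sr(R)\leq1$, then $SL_3(R)=EL_3(R)$, and the maps $K_2(3,R)\to K_2(n,R)\to K_2(R)$ are bijective for $n\geq3$ \cite{Kal2,ST}. Consequently $St_3(R)\to St(R)$ is injective. Also, an element of $St_n(R)$ whose matrix lies in $SL_3(R)$ comes from $St_3(R)$.
\item[(c)] $K_2(A_k)=K_2(\mathbb{Z})$ \cite{Qui}, and this group is the image of $K_2(3,\mathbb{Z})$ \cite{Mil}.
\end{itemize}

\begin{lem}\label{lem:rel}
For $n\geq3$ and $k\geq0$ there is $c'$ with the following property. If $I$ is an ideal of finite index in $A=A_k$, then every $g\in EL_n(A,I)$ can be written as $g=\tau h$, where $h\in EL_3(A,I)$ and $\tau$ is a product of at most $c'$ elements of $T_n(I)$.
\end{lem}

\begin{proof}
Let $\ell$ be as in Theorem~\ref{thm:vas}. We first show that for some $c'$, independent of $I$, the following holds.
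\begin{itemize}
\item[$(*)$] Let $\tilde b\in St_n(A)$ be a product of at most $\ell$ generators, whose matrix modulo $I$ lies in $SL_3(A/I)$. Then $\tilde b=\tilde\tau\tilde b_3$, where $\tilde b_3$ comes from $St_3(A)$ and $\tilde\tau$ is a product of at most $c'$ conjugates of generators $x_{ij}(a)$ with $a\in I$.
\end{itemize}
If not, choose counterexamples $(I_i,\tilde b_i)$ for $c'=i$. Let $R$ be a non-principal ultrapower of $A$, and let $J$ be the ultraproduct of the $I_i$. The words $\tilde b_i$ have bounded length, so they define an element $\tilde b\in St_n(R)$. The ring $R/J$ is an ultraproduct of finite rings, whence $\sr(R/J)\leq1$. By (b) and (a), $\tilde b=\tilde\tau\tilde b_3$, where $\tilde b_3$ comes from $St_3(R)$ and $\tilde\tau$ is a finite product of conjugates of generators $x_{ij}(a)$ with $a\in J$. Applying the natural homomorphism from $St_n(R)$ to the ultrapower of $St_n(A)$, we obtain decompositions of the same length for almost all $i$. This contradiction proves $(*)$.

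Now let $g\in EL_n(A,I)$, and choose a lift $\tilde g\in St_n(A)$ with trivial image in $St_n(A/I)$. Write $g=bh_0$ as in Theorem~\ref{thm:vas}, so that $h_0\in SL_3(A)=EL_3(A)$. Lift $b$ to a product $\tilde b$ of at most $\ell$ generators, and lift $h_0$ to $\tilde h_0\in St_3(A)$. In $St(A)$, the elements $\tilde g$ and $\tilde b\tilde h_0$ differ by an element of $K_2(A)$. By (c) we can change the lift $\tilde h_0$ so that they are equal. Then $\tilde b\tilde h_0$ has trivial image in $St(A/I)$.

Since $b\equiv h_0^{-1}$ modulo $I$, we may write $\tilde b=\tilde\tau\tilde b_3$ as in $(*)$, and we regard $\tilde b_3$ as an element of $St_3(A)$. Then $\tilde b_3\tilde h_0$ has trivial image in $St(A/I)$, hence in $St_3(A/I)$ by (b). By (a), its matrix $h$ lies in $EL_3(A,I)$. Finally $g=\tau h$, where $\tau$ is the matrix of $\tilde\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
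Put
$$
\varepsilon_0=\min\Bigl\{\frac{\eta(3)}5,\ \frac1{1000},\ \frac1{12c'+4}\Bigr\},
$$
where $c'$ is given by Lemma~\ref{lem:rel}. Choose a surjection $A_k\to A$, and pull $f$ back along the induced surjection $EL_n(A_k)\to\Gamma$.

By Lemma~\ref{lem:ideal}, $A_k$ has an ideal $I$ of finite index such that $\nu\leq5\varepsilon_0$ on $T_n(I)$. As $n\geq6$, case $(1)$ of Theorem~\ref{thm:gap} applies with $r=3$. It gives $\nu\leq2\varepsilon_0$ on $EL_3(A_k,I)$. By Lemma~\ref{lem:rel} and Lemma~\ref{lem:basic}$(1)$,
$$
\nu(g)\leq(6c'+2)\varepsilon_0\leq1/2\qquad\text{for all }g\in EL_n(A_k,I).
$$
The image $N$ of $EL_n(A_k,I)$ in $\Gamma$ is normal, and it has finite index by Lemma~\ref{lem:index}. Proposition~\ref{prop:finite} completes the proof.
\end{proof}

\begin{rem}
Several questions are left open. For $n=3,4,5$ we obtain Ulam stability only when $\sr(A)\leq n-1$. The obstacle is that Lemma~\ref{lem:conj} doubles the size of the matrices. The threshold $\varepsilon_0$ in Theorem~\ref{thm:main} depends on $k$ through Theorem~\ref{thm:vas}, and we do not know whether this is necessary.

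Our method also does not decide whether universal lattices are boundedly generated by elementary matrices, since it applies equally to $\mathbb{C}[x]$. It relies on the absence of small subgroups in the target. It therefore gives no information on uniform stability in the normalized Hamming metric, where the results of \cite{BC,AM} for arithmetic groups come from bounded width.
\end{rem}

\end{document}
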